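\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\nn}[1]{(\ref{#1})}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\CP}{\mathbb{CP}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\diag}{diag}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Einstein metrics on the projective plane]{Infinitely many Einstein
metrics on the complex projective plane}
\author{Claude}
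\date{Autonomous unpublished manuscript}

\begin{abstract}
On the complex projective plane we construct infinitely many Einstein
metrics of positive scalar curvature, no two of which are conformally
equivalent. The same is done on every connected sum
$p\CP^2\# q\overline{\CP}{}^2$ whose signature and Euler characteristic
satisfy $0<3|\tau|\leq\chi$. The metrics collapse to an interval, and no
two of them can be joined by a smooth path of obstruction-flat metrics.
\end{abstract}
\maketitle

\section{Introduction}

Einstein metrics are the oldest source of solutions to Bach's equation
\cite{Bach}. In each even dimension they also solve its generalisation,
the vanishing of the Fefferman-Graham obstruction tensor \cite{FG}.
Branson and Gover \cite{BrGo} showed that the deformations of an
obstruction-flat structure are governed by a conformally invariant detour
complex, which is elliptic in Riemannian signature. On a closed manifold
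the moduli space of these structures therefore has finite dimensional
formal tangent spaces. This leaves open the global question of how many
solutions a given manifold carries.

The complex projective plane is a basic test case, and it is an old
problem to decide whether the Fubini-Study metric is its only Einstein
metric; see \cite{Besse} for background. That metric is infinitesimally
rigid \cite{Koiso}. It is the only Einstein metric on $\CP^2$ which has
non-negative sectional curvature \cite{GL}, and the only one which is
Hermitian \cite{LeBH}. Recently Ozuch \cite{Oz}, Li and Sun \cite{LS},
Broder and Lafuente \cite{BL}, and Chu and Stern \cite{CS} have found
positive Einstein metrics on infinitely many simply connected
4-manifolds. All of these are toric, that is, invariant under a 2-torus.
Li and Sun prove that a closed simply connected 4-manifold with a 2-torus
action has a toric Einstein metric exactly when $\chi\geq 3|\tau|$. They
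also prove that such metrics form a compact set when $\chi$ is bounded,
and that on $\CP^2$ there is just one.

Here we show that without toric symmetry both uniqueness and compactness
fail. On $\CP^2$, and on every other manifold of non-zero signature in
the range of Li and Sun, there is a sequence of Einstein metrics with
fixed positive scalar curvature and with volume tending to zero. The
metrics collapse, along flat 3-manifolds, to an interval. Over finitely
many points of the interval there is a very small Kerr or Chen-Teo
\cite{CT} gravitational instanton. Seen in a covering space, each
instanton becomes a doubly periodic array, and from a distance the array
acts as a thin wall of matter.

Several earlier ideas enter. Lindquist and Wheeler \cite{LW} proposed
that a lattice of black holes should imitate dust, and our condition at
a wall is Israel's junction condition \cite{Israel}. The closest
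precedent for the analysis is the collapse of K3 metrics to an interval,
with walls of Taub-NUT spaces, due to Hein, Sun, Viaclovsky and Zhang
\cite{HSVZ}; see also \cite{Foscolo}. The ends of the interval are closed
off along long circles, as in Anderson's Dehn filling \cite{Anderson}.
Positive Einstein metrics collapsing to an interval occur in \cite{Oz},
but there the fundamental groups grow without bound. We avoid this by the
device behind twist spinning \cite{Zeeman,Pao}. Finally we need an
infinitesimal rigidity property of the instantons. Results of this type
are due to Biquard, Gauduchon and LeBrun \cite{BGL} and to Andersson,
Araneda and Dahl \cite{AAD,AnAr}, building on \cite{Wu,LeBW}. We give a
proof of the precise form that is used.

\section{The main result}

We work with Riemannian metrics in dimension 4. We write $\nabla$ for the
Levi-Civita connection and $\Delta=\nabla^a\nabla_a$. For a symmetric
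2-tensor $h$ put
$$
\beta h=\dv h-\tfrac12\, d\tr h,\qquad Ph=-\Delta h-2\mathring{R}h .
$$
Here $\beta h$ is regarded as a vector field, and $\mathring R$ is the
usual action of the curvature, with $\mathring Rg=\Ric$. If $\Ric'$
denotes the linearisation of the Ricci tensor, then (see \cite{Besse})
\begin{equation}\label{lin}
\begin{gathered}
2\Ric'(h)=Ph+\Ric\circ h+h\circ\Ric+\Lie_{\beta h}g,\\
\beta(\Lie_Xg)=\Delta X+\Ric(X),\qquad \beta(\Ric)=0 .
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
Let $M=p\CP^2\# q\overline{\CP}{}^2$, where $0<3|p-q|\leq p+q+2$. For
each sufficiently large even integer $N$ there is a smooth metric $g_N$
on $M$, invariant under a circle action, such that
$$
\Ric(g_N)=3g_N,\qquad \Vol(g_N)=(c+o(1))N^{-4},
$$
where $c>0$ is independent of $N$. In particular $\CP^2$, with its
standard smooth structure, carries infinitely many pairwise
non-homothetic Einstein metrics.
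\end{theorem}

\begin{corollary}
Each of these manifolds carries infinitely many conformally Einstein
structures such that no two are equivalent, and no two can be joined,
even up to diffeomorphism, by a smooth path of obstruction-flat
structures.
\end{corollary}
\noindent{\bf Proof:}
By the Gauss-Bonnet formula the Weyl curvature of $g_N$ satisfies
$\int|W|^2=8\pi^2\chi(M)-6\Vol(g_N)$. This takes infinitely many values.
The integral is conformally invariant, and its gradient is a multiple of
the Bach tensor, so it is constant along a smooth path of Bach-flat
metrics. \quad$\Box$

\medskip

The remaining sections prove the theorem. A tensor will be called
{\em invariant} if it is preserved by the circle action at hand. In
coordinates $(t,x,y,s)$ we write
$$
\delta=dt^2+dx^2+dy^2+ds^2,\qquad H=dt^2-dx^2-dy^2-ds^2 .
$$
From now on the indices $a,b,c$ run over $x,y,s$, and $\Delta_0$ is the
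flat Laplacian in these variables. For any function $U(x,y,s)$ we have
$\beta_\delta(UH)=0$. So $UH$ solves the linearised Ricci-flat equation
at $\delta$ wherever $U$ is harmonic.

\section{The instantons and their deformations}\label{inst}

We use the description of toric Hermitian instantons due to Tod
\cite{Tod} and to Biquard and Gauduchon \cite{BiGa}. That the Chen-Teo
metrics are Hermitian was discovered by Aksteiner and Andersson \cite{AA}.

Let $(\rho,\varphi,s)$ be cylindrical coordinates on $\bR^3$, and let $R$
be the distance to the origin. Take $A>0$, points $s_1<s_2<\cdots$, and
weights $a_i>0$ with sum 1. Put $R_i=(\rho^2+(s-s_i)^2)^{1/2}$ and
$\Omega=A+\sum a_iR_i$. With $|d\Omega|^2=\Omega_\rho^2+\Omega_s^2$, set
\begin{gather*}
V=\frac{\Omega}{A}\Big(\frac{\Omega\,\Omega_\rho}{\rho\,|d\Omega|^2}-1\Big),
\qquad
F=\frac1A\Big(\frac{\Omega^2\Omega_s}{|d\Omega|^2}-2As-\sum a_i(s-s_i)R_i\Big),\\
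g=V^{-1}(dt-Fd\varphi)^2+V\big(|d\Omega|^2(d\rho^2+ds^2)+\rho^2d\varphi^2\big).
\end{gather*}
We need the following results of \cite{BiGa}. For $\rho>0$ the metric $g$
is Ricci-flat. The metric $\Omega^{-2}g$ is K\"ahler, with scalar
curvature a positive multiple of $1/\Omega$, and its complex structure
$J$ satisfies $J\grad_g\Omega=\pm\xi$, where $\xi=\pa_t$. The points
$s_i$ cut the axis into intervals, on each of which $\Omega_s$ and $F$
are constant, provided that $\Omega_s\neq0$ there. Attach to each
interval the vector $2\pi\Omega_s\cdot(F,1)$ in the $(t,\varphi)$-plane.
Suppose that all pairs of consecutive vectors are bases of one lattice.
Then, after dividing by this lattice, $g$ and $J$ extend smoothly to a
complete toric manifold $Z$, and the vectors are the normals of its
moment polygon.

We use just two sets of data:
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{l|cccc}
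 & A & (s_i) & (a_i) & \ell\\ \hline
\text{Kerr} & \sqrt3 & (-1,3) & (\frac34,\frac14) & \pi(6+4\sqrt3)\\
\text{Chen-Teo} & 1/\sqrt2 & (-1,0,1) & (\frac14,\frac12,\frac14) & \pi(2+3/\sqrt2)
\end{array}
$$
The vectors are $(0,-2\pi),(\ell,\pi),(0,2\pi)$ in the first case, and
$(0,-2\pi)$, $(\ell,-\pi)$, $(\ell,\pi)$, $(0,2\pi)$ in the second. So in
both cases $Z$ is smooth, and its end is the quotient of
$\bR\times\{R>R_0\}$ by
\begin{equation}\label{twist}
(t,x,y,s)\sim(t+\ell,-x,-y,s).
\end{equation}
The field $\xi$ generates a circle action of period $2\ell$. Its fixed
points lie over the $s_i$. It has isotropy $\bZ_2$ over the two unbounded
intervals, and is free elsewhere. One fixed point is the minimum of
$\Omega$ and the others are saddles.

The fields $J\pa_t$ and $J\pa_\varphi$ grow at most linearly, so they are
complete, and $(Z,J)$ is the toric surface whose fan is spanned by the
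listed vectors. This is $\CP^1\times\mathbb{C}$ in the first case, and
its blow-up at one point in the second. It follows that
\begin{equation}\label{cohom}
H^1(Z,\mathcal{O})=0,\qquad H^1(Z,T^{1,0})=0 .
\end{equation}
For the product this is the K\"unneth formula. It passes to the blow-up
because holomorphic vector fields span the tangent space at the point
blown up.

On the end, the components of an invariant tensor are functions of
$(x,y,s)$. The notation $O(R^\kappa)$ will include the bound
$O(R^{\kappa-i})$ on $i$th derivatives. For solutions of our elliptic
equations these bounds follow from the undifferentiated one, by interior
estimates on the cover. Both sets of data have $\sum a_is_i=0$ and
$\sum a_is_i^2=A^2$. Expanding, we find $V=1+2A/R+O(R^{-2})$,
$|d\Omega|^2=1+\rho^2O(R^{-4})$ and $F=\rho^2O(R^{-3})$. Hence
\begin{equation}\label{asym}
g=\delta+2UH+O(R^{-2}),\qquad U=-A/R .
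\end{equation}
We put $U_1=-AR/2$, so that $\Delta_0U_1=U$. Rescaling $g$, together with
the coordinates, multiplies $A$ and $\ell$ by the same factor. We write
$\mu=A/\ell$.

Some standard facts about $\Delta$ will be used. By Kato's inequality and
the maximum principle, a harmonic vector field which tends to zero
vanishes. If $f=O(R^{-11/4})$ is an invariant function or vector field,
then $\Delta X=f$ has an invariant solution $X=O(R^{-3/4})$; this follows
by exhaustion, with $R^{-3/4}$ as a barrier. By \nn{asym} we have
$\Delta s=O(R^{-3})$, so there is an invariant harmonic function
$\tilde s=s+O(R^{-3/4})$. Put
$$
\Theta=\nabla^2\tilde s=O(R^{-2}).
$$
This is trace-free and satisfies $P\Theta=0$. It is not zero, since a
Ricci-flat 4-manifold with a non-zero parallel vector field is flat.

\begin{lemma}\label{harm}
An invariant harmonic vector field $X=O(R^{1/4})$ is a linear combination
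of $\xi$ and $\grad\tilde s$. If it is Killing, then it is a multiple
of $\xi$.
\end{lemma}
\noindent{\bf Proof:}
The components satisfy $\Delta_0X=O(R^{-11/4})$, so $X$ is a constant
vector plus $O(R^{-3/4})$. By \nn{twist} the constant lies in the span of
$\pa_t$ and $\pa_s$. Subtract the corresponding combination and apply the
maximum principle. The last claim holds because $\Theta\neq0$.
\quad$\Box$

\begin{proposition}\label{rigid}
If $h=O(R^{-3/4})$ is invariant and $Ph=0$, then $h$ is a multiple
of $\Theta$.
\end{proposition}
\noindent{\bf Proof:}
By \nn{lin} the field $\beta h$ is harmonic, and hence zero. So
$g_\nu=g+\nu h$ is Ricci-flat modulo $\nu^2$. All calculations below are
modulo $\nu^2$, and a dot denotes the coefficient of $\nu$.

We first show, following the method of \cite{Wu,LeBW,AAD}, that $g_\nu$
is conformally K\"ahler. The self-dual Weyl curvature of $g$ has
eigenvalues $(2\lambda,-\lambda,-\lambda)$, where $\lambda$ is a positive
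multiple of $\Omega^{-3}$. Let $2\lambda_\nu$ be the top eigenvalue for
$g_\nu$, and put $\widehat g_\nu=\lambda_\nu^{2/3}g_\nu$. The K\"ahler
metric $\widehat g=\widehat g_0$ is complete. On the cover of the end it
is asymptotic to a multiple of $R^{-2}\delta$, and so has bounded
geometry. Call a tensor {\em tame} if it, and each of its covariant
derivatives, has $\widehat g$-norm at most a constant times $R^{1/4}$.
The volume of $\widehat g$ is distributed like $R^{-2}dR$, so tame
tensors are square integrable. The variation of the Weyl curvature is
$O(R^{-11/4})$. Hence the variations of $\widehat g_\nu$, and of the
endomorphism $\Psi=\lambda_\nu^{-1}W^+(g_\nu)$, are tame.

Now take all operations with respect to $\widehat g_\nu$, and write $S$
for its scalar curvature. By the Bianchi identity and its conformal
covariance, $\Psi$ is divergence-free. It therefore satisfies the
Weitzenb\"ock formula (see \cite{LeBW})
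$$
-\Delta\Psi+\tfrac12S\Psi-6W^+\circ\Psi+2\langle W^+,\Psi\rangle I=0 .
$$
Write $\Psi=3e\otimes e-I+\nu\phi$, where $e$ is a unit top eigenvector
and $\phi$ is a trace-free symmetric endomorphism of $e^\perp$. Note that
$W^+$ is proportional to $\Psi$. At $\nu=0$ we have $W^+=\frac1{12}S\Psi$
and $\nabla e=0$. The part of $\Delta(e\otimes e)$ in
$e^\perp\otimes e^\perp$ is quadratic in $\nabla e$, and so does not
contribute. Taking the trace-free part of the formula on $e^\perp$ gives
$$
-\Delta\phi+\tfrac32S\phi=0 .
$$
Since $S>0$ and $\phi$ is tame, $\phi=0$. Thus $e\otimes e$ is
divergence-free. If $\nabla e=\theta_2\otimes e_2+\theta_3\otimes e_3$ in
a frame of $e^\perp$, then the components of this divergence along $e_2$
and $e_3$ are non-zero multiples of $J\theta_2$ and $J\theta_3$. So
$\nabla e=0$, and $\widehat g_\nu$ is K\"ahler for a complex structure
$J_\nu$ with $\dot J$ tame.

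It follows that $S=12\lambda_\nu^{1/3}$, so that
$S^{-2}\widehat g_\nu$ is Ricci-flat. As in \cite{Der}, this implies that
$\eta=J_\nu\grad S$ is Killing for both metrics, and that
\begin{equation}\label{scal}
S^3+6S\Delta S-12|dS|^2=0 .
\end{equation}
At $\nu=0$ the field $\eta$ is a non-zero multiple of $\xi$, which
preserves $g_\nu$. So $\dot\eta$ is an invariant Killing field of $g$.
As $\eta=-12J_\nu\grad_{g_\nu}\lambda_\nu^{-1/3}$, we have
$\dot\eta=O(R^{1/4})$. By Lemma \ref{harm}, $\dot\eta$ is a multiple of
$\xi$. After multiplying $\widehat g_\nu$ by a constant depending on
$\nu$, we may assume that $\dot\eta=0$. This does not affect \nn{scal}.

Next we fix the complex structure. By \nn{cohom} and averaging,
$\dot J=-\Lie_XJ$ for an invariant vector field $X$. We claim that $X$ is
tame. Let $\mathsf n=\grad_g\Omega=\pa_R+O(R^{-1})$. Then
$\Lie_{\mathsf n}X=\pm\dot J\xi$, which has $\widehat g$-norm at most
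$CR^{-3/4}$. Also $\Lie_{\pa_R}(R^{-2}\delta)\leq0$, and so
$\Lie_{\mathsf n}\widehat g\leq CR^{-2}\widehat g$. Integrating along
$\mathsf n$ gives $|X|_{\widehat g}\leq CR^{1/4}$, and interior estimates
for $\bar\pa$ give the claim. Adding $\nu\Lie_X\widehat g$ to
$\widehat g_\nu$, we may assume that $\dot J=0$.

The variation $\alpha$ of the K\"ahler form is now a tame, closed,
invariant $(1,1)$-form. It satisfies $\iota_\eta\alpha=-d\dot S$, and
$\dot S=O(R^{-3/4})$. At a zero of $\eta$, equation \nn{scal} reads
$S^2=6\dv(J\eta)$, and the right side does not depend on the metric. So
$\dot S$ vanishes at the fixed points. The group $H_2(Z)$ is generated by
the spheres over the bounded intervals of the axis. The integral of
$\alpha$ over such a sphere is proportional to the difference of the
values of $\dot S$ at its poles. Thus $\alpha$ is exact, and by
\nn{cohom} we have $\alpha=i\pa\bar\pa\psi$ for an invariant real
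function $\psi$. Contracting with $\eta$, and evaluating the constant at
a fixed point, we obtain
\begin{equation}\label{moment}
\dot S=\tfrac12\langle dS,d\psi\rangle .
\end{equation}
Since $\grad S$ is a constant multiple of $\mathsf n$, this shows that
$|\psi|\leq CR^{1/4}$. As $\Delta\psi$ is tame, so is $\psi$.

The variation of the scalar curvature of a K\"ahler metric differs from
the right side of \nn{moment} by a non-zero multiple of
$\mathcal{D}^*\mathcal{D}\psi$, where
$\mathcal{D}\psi=\bar\pa(\grad\psi)^{1,0}$. So
$\mathcal{D}^*\mathcal{D}\psi=0$. Integration by parts is allowed for
tame tensors, and gives $\mathcal{D}\psi=0$. Therefore the deformation
$\widehat g_\nu$ is generated by the tame holomorphic vector field
$\frac12\grad\psi$.

We return to the metric $g$. Since $g_\nu$ is a constant multiple of
$S^{-2}\widehat g_\nu$, we have shown that $h=c_0g+\Lie_Yg$, with $c_0$
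constant and $Y=O(R^{5/4})$ invariant. Evaluating on $(\xi,\xi)$ at
infinity gives $c_0=0$. Then $\Delta Y=\beta h=0$. The identity
$\nabla^2Y=\Rm*Y+\nabla h$, in schematic form, gives
$\pa^2Y=O(R^{-7/4})$. So $\pa Y$ is a constant matrix plus
$O(R^{-3/4})$. This matrix is skew, annihilates $\pa_t$, and commutes
with the rotation in \nn{twist}. After subtracting a multiple of the
Killing field $\pa_\varphi$, we therefore have $Y=O(R^{1/4})$. Lemma
\ref{harm} completes the proof. \quad$\Box$

\medskip

We also need the bounded solutions. Let $h^\infty$ be a constant
symmetric tensor preserved by \nn{twist}. It can be written as
\begin{equation}\label{const}
h^\infty=c_0\delta+\Lie_{X_0}\delta,\qquad X_0=X_1+c_1s\pa_s+c_2s\pa_t,
\end{equation}
where $X_1$ is a linear vector field on the $(x,y)$-plane. Let
$\Gamma^i_{kl}$ be the linearised Christoffel symbols of $\delta+2UH$.
They are linear in $dU$, so there are constant vectors $e^b$ such that,
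for any function $U$,
\begin{equation}\label{eb}
2\Gamma^i_{kl}(\pa_kX_0^l)\,\pa_i=-e^b\pa_bU .
\end{equation}

\begin{lemma}\label{bounded}
There is an invariant solution of $Ph=0$ on $Z$ of the form
$h=h^\infty+T^{ab}\pa_a\pa_bU_1+O(R^{-7/4})$. Here $T^{ab}=T^{ba}$ are
constant tensors, and
\begin{equation}\label{Tss}
T^{ss}=2(c_0+c_1-\dv X_1)H+2\Lie_{X_0}H+\Lie_{se^s}\delta .
\end{equation}
\end{lemma}
\noindent{\bf Proof:}
We have $\Gamma^i_{kk}=0$ and, as $U$ is harmonic,
$\pa_k\Gamma^i_{kl}=0$. So \nn{eb} gives
$\Delta(X_0+e^b\pa_bU_1)=O(R^{-3})$. Hence there is an invariant harmonic
vector field $X=X_0+e^b\pa_bU_1+O(R^{-3/4})$. By \nn{lin}, the tensor
$h=c_0g+\Lie_Xg$ satisfies $Ph=0$. Modulo $O(R^{-7/4})$ it equals
$$
h^\infty+2c_0UH+2(X_0U)H+2U\Lie_{X_0}H+\Lie_{e^b\pa_bU_1}\delta .
$$
Now use $U=\Delta_0U_1$ and $x^b\pa_aU=2\pa_a\pa_bU_1-\delta_{ab}U$.
\quad$\Box$

\section{The limit metric}

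Regard $S^3$ as the product of the torus $\bR^2/\bZ^2\ni(x,y)$ with a
closed interval, where the $x$-circle is collapsed at the left end and
the $y$-circle at the right end. On $\bR\times S^3$ let $\cG$ be the
group generated by the translations in $t,x,y$ and by
$(x,y)\mapsto(-x,-y)$. After a change of $t$ by a function on the
interval, a $\cG$-invariant metric takes the form $d\sigma^2+G(\sigma)$.
Here $G$ is a $3\times3$ matrix in $t,x,y$, with $G_{tx}=G_{ty}=0$. Put
$$
v=(\det G)^{1/2},\qquad K=\tfrac12G^{-1}G' .
$$

Fix positive numbers $\mu_1,\dots,\mu_n$. Consider continuous
$\cG$-invariant metrics which are smooth on each of the closed pieces cut
out by $n$ {\em walls} $\{\sigma=\sigma_j\}$. Let $\sigma_0$ and
$\sigma_{n+1}$ be the ends of the interval, and write $[\,\cdot\,]$ for
the jump across a wall. We call such a metric a {\em wall metric} if it
satisfies $\Ric=3g$ off the walls, and if at the $j$th wall
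\begin{equation}\label{wall}
[K]=4\pi\mu_j\,v^{-1}G_{tt}\,\diag(1,-1,-1).
\end{equation}

\begin{proposition}\label{limit}
There is a wall metric $g_0$. Suppose that $h$ is continuous, piecewise
smooth and $\cG$-invariant, and that $g_0+\nu h$ is a wall metric modulo
$\nu^2$, with the same walls. Then $h=\Lie_Xg_0$, where $X$ is
continuous, piecewise smooth, $\cG$-invariant and tangent to the walls.
\end{proposition}
\noindent{\bf Proof:}
Off the walls the Einstein equation is
\begin{equation}\label{ode}
(vK)'=-3vI,\qquad (\tr K)^2-\tr K^2=-6 .
\end{equation}
By smoothness, $vK$ equals $c\Pi$ at the left end and $-c'\Pi'$ at the
right end. Here $c,c'>0$, and $\Pi,\Pi'$ are projections of the
$(x,y)$-plane onto the lines of $\pa_x,\pa_y$, extended by zero on
$\pa_t$. Put
$$
b=3\int_{\sigma_0}^{\sigma_{n+1}}v,\qquad
z=\frac3b\int_{\sigma_0}^\sigma v,\qquad
\kappa_j=\frac{4\pi\mu_j}{b}\,G_{tt}(\sigma_j).
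$$
Let $m_j=\kappa_1+\dots+\kappa_j$, with $m_0=0$, and let $m$ be the step
function equal to $m_j$ on $(\sigma_j,\sigma_{j+1})$. Then
$$
vK=c\Pi-bzI+bm\diag(1,-1,-1).
$$
At the right end this gives $m_n=1$, and $c\Pi+c'\Pi'=2bI$ on the plane.
So $c=c'=2b$ and $\Pi+\Pi'=I$ on the plane. As $K$ is self-adjoint, $G$
is diagonal, say $G=\diag(e^{2\alpha_t},e^{2\alpha_x},e^{2\alpha_y})$.
The second equation of \nn{ode} becomes $3v^2=b^2D$, where
$$
D=Q+(m-z)^2,\qquad Q=4z(1-z).
$$
Hence
\begin{equation}\label{sol}
d\sigma=\frac{dz}{\sqrt{3D}},\qquad
d(\alpha_t,\alpha_x,\alpha_y)=(m-z,\;2-z-m,\;-z-m)\frac{dz}{D}.
\end{equation}
Since $v$ is continuous, the $j$th wall lies at
$z_j=\frac12(m_{j-1}+m_j)$.

Conversely, take any $0=m_0<m_1<\dots<m_n=1$. Then \nn{sol} defines a
metric for which $b^2=3v^2/D$ is constant, and it solves \nn{ode}. Near
$z=0$ the functions $G_{tt}$ and $G_{yy}$ are multiples of
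$(4-3z)^{2/3}$, while $G_{xx}$ is a multiple of $z(4-3z)^{-1/3}$. So the
metric is smooth there for exactly one choice of the additive constant in
$\alpha_x$. The other end fixes $\alpha_y$ in the same way. It remains to
impose
$$
b\kappa_j=4\pi\mu_je^{2\alpha_t(z_j)},\qquad \kappa_j=m_j-m_{j-1}.
$$
Adding a constant to $\alpha_t$ multiplies the left side by a positive
factor, and the right side by its square. So one of these equations fixes
that constant. The others say that $\kappa_je^{-2\alpha_t(z_j)}/\mu_j$ is
independent of $j$.

On the closed simplex of the variables $m_1,\dots,m_{n-1}$ consider the
continuous function
$$
\mathcal{E}=\sum_{j=1}^n\kappa_j\log\frac{\kappa_j}{\mu_j}
+\int_0^1\log\Big(1+\frac{(m-z)^2}{Q}\Big)dz .
$$
Here $|m-z|$ is the distance from $z$ to $\{m_0,\dots,m_n\}$. In the
interior,
$$
\frac{\pa\mathcal{E}}{\pa m_j}
=\log\frac{\kappa_j}{\mu_j}-\log\frac{\kappa_{j+1}}{\mu_{j+1}}
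+2\alpha_t(z_{j+1})-2\alpha_t(z_j).
$$
So the wall metrics correspond to the interior critical points.

The integral term is convex. To see this, substitute
$z=m_{j-1}+\theta\kappa_j$ on $[m_{j-1},m_j]$. The integrand becomes
$\kappa\log(1+\theta_0^2\kappa^2/Q)$, where $\kappa=\kappa_j$ and
$\theta_0=\min(\theta,1-\theta)$. Regard this as a function of
$(\kappa,Q)$, and put $a=\theta_0^2\kappa^2/(Q+\theta_0^2\kappa^2)$. Its
second derivative in $\kappa$ is $2a(3-2a)/\kappa$, and its Hessian
determinant is $a^2(3-2a)/Q^2$. So it is convex. It decreases in $Q$,
which is a concave function of the $m_j$, and the claim follows. The
first term of $\mathcal{E}$ has positive definite Hessian, and has inward
slope $-\infty$ at the boundary. Thus $\mathcal{E}$ has a unique interior
critical point, and this is non-degenerate. It gives $g_0$. For $n=1$,
the case needed for $\CP^2$, there are no variables and the wall is at
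$z=\frac12$.

Finally, each step of the reduction to \nn{sol} is valid modulo $\nu^2$
for $g_0+\nu h$. By non-degeneracy the $m_j$, and then the three additive
constants, are unchanged to first order. So $g_0+\nu h$ differs from
$g_0$ only by the first order changes of the coordinates $z$ and $t$.
These are generated by a vector field $X$ as stated. \quad$\Box$

\medskip

For $1\leq j\leq n$ choose a point $q_j$ with
$\sigma_{j-1}<\sigma(q_j)<\sigma_j$. Choose also a smooth function
$\psi_j(\sigma)\geq0$, compactly supported in $(\sigma_{j-1},\sigma_j)$,
with $\psi_j(q_j)=1$. These will be used to fix the gauge.

\begin{lemma}\label{gauge}
Let $X=v\,\omega_1(\sigma)\pa_\sigma+\omega_2(\sigma)\pa_t$ be a
continuous, piecewise smooth vector field on $(\bR\times S^3,g_0)$.

{\rm(i)} If $\Delta X+3X=0$ off the walls, and $\omega_1(q_j)=0$ for all
$j$, then $\omega_1=0$.

{\rm(ii)} Suppose that $X$ is tangent to the walls, that $\Lie_Xg_0$ is
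continuous, and that $\Delta X+3X=d_0\pa_t+\sum d_j\psi_j\pa_\sigma$ off
the walls, with constants $d_j$. Then $\Lie_Xg_0=0$.
\end{lemma}
\noindent{\bf Proof:}
By \nn{ode} we have $v''=-9v$. A direct calculation then gives
\begin{equation}\label{vf}
\Delta X+3X=\frac{(v^3\omega_1')'-12v^3\omega_1}{v^2}\,\pa_\sigma
+\frac{(vG_{tt}\omega_2')'}{vG_{tt}}\,\pa_t .
\end{equation}
Suppose that $(v^3\omega_1')'=12v^3\omega_1$ on an interval, and that
$v\omega_1=0$ at both of its ends. Multiplying by $\omega_1$ and
integrating shows that $\omega_1=0$. For (i), apply this between
$\sigma_0$ and $q_1$. Then $\omega_1$ vanishes up to $\sigma_1$, and we
continue from left to right.

In (ii), the continuity of $\Lie_Xg_0$ means that $\omega_1'$ and
$\omega_2'$ are continuous. Integrating the $\pa_t$ component against
$vG_{tt}$ gives $d_0=0$, and then $\omega_2'=0$. On the last interval
$\omega_1=0$, as above. Suppose that $\omega_1$ vanishes to the right of
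$\sigma_j$, so that $\omega_1=\omega_1'=0$ at $\sigma_j$. If $d_j>0$,
then solving the equation from right to left gives $\omega_1>0$ and
$v^3\omega_1'<0$ at $\sigma_{j-1}$. This is impossible both at a wall and
at $\sigma_0$. Likewise $d_j<0$ is impossible. So $\omega_1$ vanishes to
the right of $\sigma_{j-1}$, and we conclude by induction. \quad$\Box$

\medskip

Near a wall we use {\em wall coordinates}. Rescale $t,x,y$ by constants
so that $G=I$ on the wall. Write the right side of \nn{wall} as
$2k\diag(1,-1,-1)$. Define $s$ by $d\sigma=(1-k|s|)ds$, with $s=0$ on the
wall. Then, for $|s|\leq2s_0$ with $s_0$ small and fixed,
\begin{equation}\label{g0}
g_0=\delta+2k|s|H+sB+B_2(s).
\end{equation}
Here $B$ is constant, and $B_2$ is piecewise smooth and vanishes to
second order at $s=0$. We use these coordinates to define the smooth
structure across the wall.

\begin{lemma}\label{junction}
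Let $h$ be continuous, piecewise smooth and $\cG$-invariant. Suppose that
it has the value \nn{const} on a wall, and that $[\pa_sh]=2kT^{ss}$, with
$T^{ss}$ as in \nn{Tss}. Then $g_0+\nu h$ satisfies \nn{wall} modulo
$\nu^2$, and $[\beta h]=0$.
\end{lemma}
\noindent{\bf Proof:}
On the universal cover put $\bar X=X_0+\frac12ks|s|e^s$. This field is
$C^1$ and tangent to the wall. The tensor $h_1=c_0g_0+\Lie_{\bar X}g_0$
is $\cG$-invariant and agrees with $h$ on the wall. Comparing \nn{g0}
with \nn{Tss}, we find
$$
h=h_1-2k(\dv X_1)|s|H+h_2,
$$
where $h_2$ is $C^1$ and vanishes on the wall. The term $h_2$ affects
neither assertion.

A constant rescaling of the metric preserves \nn{wall}. The flow of
$\bar X$ preserves $[K]$ and $G_{tt}$ on the wall, and it multiplies $v$
by $1+\nu\dv X_1$. The middle term multiplies $[K]$ by $1-\nu\dv X_1$.
So \nn{wall} is preserved.

The middle term contributes nothing to $[\beta h]$, since
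$\beta_\delta(|s|H)=0$. Also $\beta h_1=\Delta\bar X+3\bar X$, and we may
compute its jump at the origin, where $\bar X=0$. The jump of
$\pa_s^2\bar X$ is $2ke^s$. By \nn{eb} with $U=k|s|$, the jump of the
Christoffel terms is $-2ke^s$. \quad$\Box$

\section{The approximate solutions}

Let $M$ be as in Theorem \ref{main}. Take a list $Z_1,\dots,Z_n$ which
consists of $|\tau(M)|$ copies of the Chen-Teo instanton and
$\frac12(\chi(M)-3|\tau(M)|)$ copies of the Kerr instanton. Let $\mu_j$
be the ratio $A/\ell$ for $Z_j$, and let $g_0$ be the corresponding wall
metric. Scale the metric $g^j$ of $Z_j$ so that its length $\ell$ is
$\ell_j=G_{tt}(\sigma_j)^{1/2}$, and put $A_j=\mu_j\ell_j$.

Let $N$ be large and even, and put $\ve=(N^2+1)^{-1/2}$. In the complex
$(x,y)$-plane consider the square lattice
$$
\Lambda=(N+i)^{-1}\bZ[i]\supset\bZ^2,
$$
which has side $\ve$. The group $\Lambda/\bZ^2$ acts freely on $S^3$, and
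the quotient is a lens space $\Sigma$. Divide $\bR\times\Sigma$ by
$(t,x,y)\sim(t+\ve^2,-x,-y)$. This gives a closed 4-manifold on which
$\pa_t$ generates a circle action.

In the coordinates of the $j$th wall, $(x,y)$ ranges over a flat torus
$\bT$. The tori $\ve^{-1}\bT$ lie in a compact family, and by \nn{wall}
\begin{equation}\label{area}
k\Area(\bT)=2\pi\ve^2A_j .
\end{equation}
The identification is \nn{twist} with $\ell=\ve^2\ell_j$, so it agrees
with that for the end of $(Z_j,\ve^4g^j)$. Let $r$ be the distance to the
origin in $\bT\times\bR$, and fix a large $R_0$. Identifying $r$ with
$\ve^2R$, we replace $\{r\leq R_0\ve^2\}$ by the compact part
$\{R\leq R_0\}$ of $Z_j$, which we call a {\em core}. Doing this at each
wall gives a manifold $M_N$ with a circle action.

\begin{lemma}\label{top}
$M_N$ is diffeomorphic to $M$.
\end{lemma}
\noindent{\bf Proof:}
Before the cores are inserted, the orbit space is the quotient of
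$\Sigma$ by $(x,y)\mapsto(-x,-y)$. Each of the two solid tori has a ball
as its quotient, so the orbit space is $S^3$. The exceptional orbits form
two arcs in each ball. These arcs join the four points of
$\frac12\Lambda/\Lambda$ in pairs which differ by half the collapsed
circle. In the basis $(N+i)^{-1},i(N+i)^{-1}$ of $\Lambda$, the collapsed
circles are $(N,1)$ and $(-1,N)$. They differ modulo 2, so the four arcs
form a single closed curve.

Inserting a core does not change the orbit space, and it cuts this curve.
So the free orbits of $M_N$ are parametrised by the complement in $S^3$
of finitely many disjoint tame arcs and points. That complement is simply
connected. Hence $\pi_1(M_N)$ is generated by an orbit, and an orbit
contracts to a fixed point. Thus $M_N$ is simply connected.

The Euler characteristic is the number of fixed points, which is
$\chi(M)$. By the $G$-signature theorem, the signature is the sum over
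the fixed points of the sign of the product of the two weights. In the
complex orientation of $Z_j$ this sign is $+1$ at the minimum of $\Omega$
and $-1$ at a saddle. So a Kerr core contributes $0$. The Chen-Teo cores
are all inserted with the same orientation, so they all contribute $1$,
or all contribute $-1$. Thus $|\tau(M_N)|=|\tau(M)|$.

We now use the theorem of Fintushel and Pao \cite{Fin,Pao}, completed by
the Poincar\'e conjecture (see also \cite{GW}). It states that a closed
simply connected 4-manifold with a non-trivial smooth circle action is
diffeomorphic to a connected sum of copies of $S^4$, $\pm\CP^2$ and
$S^2\times S^2$. As $\tau\neq0$, a summand $\pm\CP^2$ occurs. Since
$\CP^2\#(S^2\times S^2)\cong2\CP^2\#\overline{\CP}{}^2$, the manifold is
determined by $\chi$ and $|\tau|$. \quad$\Box$

\medskip

Let $U_\ve$ be the solution of $\Delta_0U_\ve=4\pi\ve^2A_j\delta_0$ on
$\bT\times\bR$ which is asymptotic to $k|s|$, where $\delta_0$ is the
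Dirac mass at the origin. It exists by \nn{area}. Near the origin put
$U'=U_\ve+\ve^2A_j/r$. By scaling, for some small $c>0$,
\begin{align*}
|\pa^i(U_\ve-k|s|)|&\leq C_i\ve^{1-i}e^{-c|s|/\ve}&&\text{for }|s|\geq\ve,\\
|\pa^iU'|&\leq C_i\ve^{1-i}&&\text{for }r\leq2c\ve .
\end{align*}
Here and below, constants are independent of $N$. By \nn{asym} we have
$\ve^4g^j=\delta-2\ve^2A_jH/r+\gamma_2$, with
$|\pa^i\gamma_2|\leq C_i\ve^4r^{-2-i}$. Let $\zeta$ be a cut-off
function, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Define
$g_\ve=\ve^4g^j$ on the core. Outside the core, for $|s|\leq s_0$, put
\begin{align*}
g_\ve={}&\delta+2U_\ve H+sB+\big(1-\zeta(|s|/\ve)\big)B_2\\
&+\zeta\Big(\frac r{c\ve}\Big)\gamma_2
-\zeta\Big(\frac r{R_0\ve^2}\Big)(2U'H+sB).
\end{align*}
For $|s|\geq2\ve$ this is $g_0+2(U_\ve-k|s|)H$. We cut off the last term
in $s_0\leq|s|\leq2s_0$, and set $g_\ve=g_0$ elsewhere. This defines a
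smooth invariant metric on $M_N$. Extend $r$ by the constant $R_0\ve^2$
on the cores, and by $s_0$ where $|s|\geq s_0$ and away from the walls.
In wall coordinates, $\gamma=g_\ve-\delta$ satisfies
\begin{equation}\label{gamma}
|\pa^i\gamma|\leq C_ir^{-i}\vartheta,\qquad \vartheta=r+\ve^2/r .
\end{equation}

\begin{lemma}\label{error}
The tensor $E=\Ric(g_\ve)-3g_\ve$ satisfies
$|\nabla^iE|\leq C_i\ve^3r^{-3-i}$.
\end{lemma}
\noindent{\bf Proof:}
For $r\leq2R_0\ve^2$ we have changed a Ricci-flat metric by a relative
amount of order $\ve$, at the scale $\ve^2$. So $|E|\leq C\ve^{-3}$.

For $2R_0\ve^2\leq r\leq c\ve$ we have added $\gamma'=2U'H+sB$ to the
Ricci-flat metric $\ve^4g^j$. Here $\Ric_\delta'(\gamma')=0$ and
$|\pa^i\gamma'|\leq C_i\ve^{1-i}$. So the Ricci tensor consists of terms
of second or higher order which involve $\gamma'$. They are bounded by
$C(\ve^3r^{-3}+\ve^2r^{-2}+\ve r^{-1}+1)$.

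For $r\geq c\ve$ and $|s|\leq2\ve$, we have
$\Ric'_\delta(2U_\ve H+sB)=0$, and all other terms are bounded. For
$|s|\geq2\ve$ we have added a solution of $\Ric'_\delta=0$ to the
Einstein metric $g_0=\delta+O(s)$, up to an exponentially small cut-off
term. So $|E|\leq C(1+|s|/\ve)e^{-c|s|/2\ve}$. Derivatives are estimated
in the same way. \quad$\Box$

\section{The linearised problem}

In suitable covers, balls of radius $cr$ have uniformly bounded geometry
at the scale $r$. We use $Z_j$ on the cores, the wall coordinates near
the walls, and $\bR\times S^3$ elsewhere. Fix $\alpha\in(0,1)$, and let
$|\cdot|_{i,\alpha}$ denote the scale-invariant H\"older norms on these
balls. Put
$$
w=r^{-2}\big(r^{3/4}+(\ve^2/r)^{3/4}\big),
$$
and for invariant tensors define
$$
\|f\|_*=\sup w^{-1}|f|_{0,\alpha},\qquad
\|u\|=\sup|u|+\sup\,(rw)^{-1}|\nabla u|_{1,\alpha}.
$$
We have $r^2w\leq C$ and $r^{-2}\vartheta\leq Cw$. So
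\begin{equation}\label{sizes}
\|\Rm\|_*\leq C,\qquad \|E\|_*\leq C\ve .
\end{equation}
The integral of $w$ over $\{|s|\leq s_0\}\subset\bT\times\bR$ is at most
$C\ve^{7/4}$. In this section $u$ is an invariant vector field or
symmetric 2-tensor.

\begin{lemma}\label{deriv}
We have $\|u\|\leq C(\|\Delta u\|_*+\sup|u|)$.
\end{lemma}
\noindent{\bf Proof:}
First let $\phi$ be a function on $\bT\times\bR$, supported in
$\{R_0\ve^2\leq r\leq s_0\}$, with $|\Delta_0\phi|\leq w$. We claim that
$|\pa\phi|\leq Crw$. Consider a point $o$ with $s(o)\geq0$; the other
case is symmetric. Add a linear function of $s$ to the Green's function
with pole $o$, so that its gradient decays as $s\to-\infty$. If $d$ is
the distance to $o$, then
$$
|\pa\phi(o)|\leq C\int d^{-2}e^{-cd/\ve}w+C\ve^{-2}\int_{s\geq s(o)}w .
$$
The second term is at most $C\max(s(o),\ve)^{-1/4}$, and this is at most
$Crw$ at $o$. For the first term, suppose that $r(o)\leq C\ve$. On
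$\bR^3$ the convolution of $r^{-2}$ with $r^{-\kappa}$ is a multiple of
$r^{1-\kappa}$ when $1<\kappa<3$. Applying this with $\kappa=5/4$ and
$\kappa=11/4$ gives the bound. If $r(o)\geq C\ve$, then the region
$r\geq r(o)/2$ contributes at most $C\ve w(o)$, and the rest at most
$Cr(o)^{-2}\ve^{7/4}$. This proves the claim. Schauder estimates for
$\phi-\phi(o)$ then give
$\sup(rw)^{-1}|\pa\phi|_{1,\alpha}\leq C\|\Delta_0\phi\|_*$.

Now consider the regions $R_1\ve^2\leq r\leq s_1$, with $R_1$ large and
$s_1$ small. By \nn{gamma}, on these regions
$$
|\Delta u-\Delta_0u|\leq
C\vartheta\,(|\pa^2u|+r^{-1}|\pa u|+r^{-2}|u|),
$$
and similarly for the H\"older norms. So the $*$-norm of this difference
is at most $C(s_1+R_1^{-1})\|u\|+C\sup|u|$. Outside the regions, and near
their boundaries, $r^2w$ is bounded below in terms of $R_1$ and $s_1$.
There the required bound is the interior Schauder estimate. Cut off $u$
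near the boundaries and apply the first paragraph to its components. If
$s_1+R_1^{-1}$ is small enough, the term containing $\|u\|$ can be
absorbed. \quad$\Box$

\medskip

Consider a sequence $u_\ve$ with $\|u_\ve\|\leq C$ and $\ve\to0$. After
passing to a subsequence, it converges in $C^2$ on compact sets away from
the walls, to a tensor $\bar u$ on $\bR\times S^3$. This limit is
$\cG$-invariant, because $\Lambda$ becomes dense. After the rescaling
which preserves pointwise norms, $u_\ve$ also converges on compact
subsets of $Z_j$ to an invariant tensor $u_j$. Since
$|\pa u_\ve|\leq Crw$, the oscillation of $u_\ve$ on
$\{R_1\ve^2\leq r\leq s_1\}$ is at most $C(s_1^{3/4}+R_1^{-3/4})$. This
has two consequences.
\begin{itemize}
\item[(L1)] $\bar u$ is continuous across the walls. If $u_j^\infty$ is
its value on the $j$th wall, then $|u_j-u_j^\infty|\leq CR^{-3/4}$.
\item[(L2)] If $\bar u$ and all the $u_j$ vanish, then
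$\sup|u_\ve|\to0$.
\end{itemize}
The next lemma shows how the $1/R$ term of $u_j$ is seen from a distance.
Let $\mathcal{P}$ denote $-\Delta$ on vector fields, and $P$ on symmetric
2-tensors.

\begin{lemma}\label{flux}
Suppose also that $|\mathcal{P}u_\ve|\leq C(1+\ve^{1/3}w)$ outside the
cores, and that
$$
u_j=u_j^\infty+T^{ab}\pa_a\pa_bU_1+O(R^{-7/4})
$$
with constant $T^{ab}=T^{ba}$. Then $[\pa_s\bar u]=2kT^{ss}$ at the $j$th
wall.
\end{lemma}
\noindent{\bf Proof:}
The one-sided derivatives exist, because $\bar u$ solves an ordinary
differential equation with bounded right side. Expand $\mathcal{P}$ in
wall coordinates, and write the terms of type $(\pa^2\gamma)u$ as
divergences. By \nn{gamma} this gives
$$
|\mathcal{P}u_\ve+\pa_a\mathcal{J}^a|\leq C\vartheta w,\qquad
\mathcal{J}^a=\pa_au_\ve+\mathcal{N}^{ab}(\pa_b\gamma,u_\ve),
$$
where the $\mathcal{N}^{ab}$ are bilinear maps with universal constant
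coefficients. Integrate $\pa_a\mathcal{J}^a$ over
$\{r\geq R_1\ve^2,\ |s|\leq s_1\}$ and divide by $\Area(\bT)$. The result
is at most
$$
C\ve^{-2}\int(\vartheta w+1+\ve^{1/3}w)
\leq C(R_1^{-3/4}+s_1^{3/4}+\ve^{1/12}).
$$
Let $\ve\to0$, and then let $s_1\to0$ and $R_1\to\infty$. In the limit
the normalised fluxes through the inner and outer boundaries are equal.

Put $\mathcal{N}_0^{ab}=\mathcal{N}^{ab}(2H,u_j^\infty)$. By \nn{g0} the
outer flux tends to $[\pa_s\bar u]+2k\mathcal{N}_0^{ss}$. The inner flux
tends to $\ve^2/\Area(\bT)$, which is a constant, times the flux of the
field
$$
T^{bc}\pa_a\pa_b\pa_cU_1+\mathcal{N}_0^{ab}\pa_bU
$$
on $\bR^3$. This field is homogeneous of degree $-2$. It is
divergence-free away from the origin, as we see from the leading term of
the equation $\mathcal{P}u_j=0$, which holds outside the core. Its
distributional divergence is $(T^{ab}+\mathcal{N}_0^{ab})\pa_a\pa_bU$.
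Therefore $T^{ab}+\mathcal{N}_0^{(ab)}=T_0\delta^{ab}$ for a constant
tensor $T_0$, and the flux of the field is $4\pi A_jT_0$. By \nn{area}
the inner flux tends to $2kT_0=2k(T^{ss}+\mathcal{N}_0^{ss})$. Comparing
the two fluxes gives the result. \quad$\Box$

\medskip

We can now set up the equation to be solved. The tensors $\Theta_j$
correspond to moving the instantons across the walls, and they obstruct
the inversion of $P$. To allow for them, put $f_j=\zeta_j\Theta_j$. Here
$\zeta_j\geq0$ is an invariant function on $Z_j$, supported in the
interior of the core, with $f_j\neq0$. For an invariant symmetric
2-tensor $h$ on $M_N$ define
$$
\lambda_j(h)=\int_{Z_j}\langle\ve^{-4}h,f_j\rangle,\qquad
Y(h)=\beta h-\sum_jd\sigma(\beta h)(q_j)\,\psi_j\pa_\sigma .
$$
The integral is taken with respect to $g^j$, and $\beta$ with respect to
$g_\ve$. We have $\|f_j\|_*\leq C$ and $|\lambda_j(h)|\leq C\sup|h|$. By
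construction $d\sigma(Y(h))$ vanishes at each $q_j$. With $g=g_\ve+h$,
put
\begin{equation}\label{Phi}
\Phi(h)=2\Ric(g)-6g-\Lie_{Y(h)}g+\sum_j\lambda_j(h)f_j .
\end{equation}
By \nn{lin}, the linearisation of $\Phi$ at 0 is
$$
Lh=Ph+E\circ h+h\circ E
+\sum_j\big(d\sigma(\beta h)(q_j)\,\Lie_{\psi_j\pa_\sigma}g_\ve
+\lambda_j(h)f_j\big).
$$

\begin{proposition}\label{inverse}
For large $N$ the operator $L$ is invertible on invariant tensors, and
$\|h\|\leq C\ve^{-1/3}\|Lh\|_*$.
\end{proposition}
\noindent{\bf Proof:}
The operator is a compact perturbation of $-\Delta$, so it has index
zero, and it suffices to prove the estimate. By Lemma \ref{deriv} and
\nn{sizes}, with interpolation to control $\nabla h$ at the $q_j$, we
have $\|h\|\leq C(\|Lh\|_*+\sup|h|)$. So if the estimate fails, there is
a sequence with $\sup|h_\ve|=1$, $\|Lh_\ve\|_*\leq\ve^{1/3}$ and
$\|h_\ve\|\leq C$. Let $\bar h$ and $h_j$ be its limits. By (L2), we
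reach a contradiction by showing that they all vanish.

On $Z_j$ we have $Ph_j+\lambda f_j=0$, where
$\lambda=\int\langle h_j,f_j\rangle$. Pair this equation with $\Theta_j$
and integrate by parts. The boundary terms vanish, because
$\Theta_j=O(R^{-2})$ and $h_j=O(1)$. So $\lambda=0$. By (L1) and
Proposition \ref{rigid}, $h_j$ differs by a multiple of $\Theta_j$ from
the solution of Lemma \ref{bounded} with limit $h_j^\infty$. Hence Lemmas
\ref{flux} and \ref{junction} apply. They show that $\bar h$ satisfies
the linearisation of \nn{wall}, and that $\bar Y=Y(\bar h)$ is
continuous.

Off the walls the limit equation is
$$
2\Ric'(\bar h)-6\bar h=\Lie_{\bar Y}g_0 .
$$
Applying $\beta$ gives $\Delta\bar Y+3\bar Y=0$. The field $\bar Y$ is
$\cG$-invariant, so by Lemma \ref{gauge}(i) it has the form
$\omega_2(\sigma)\pa_t$. The left side of the equation has no
$dt\,d\sigma$ component. Indeed the $dt\,d\sigma$ part of $\bar h$ is a
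Lie derivative of $g_0$, and the rest is even in $t$. So $\omega_2$ is
constant, and $\bar h$ solves the linearised Einstein equation. By
Proposition \ref{limit} we have $\bar h=\Lie_Xg_0$, with $X$ tangent to
the walls. Now $\Delta X+3X=\beta\bar h$ has the form required in Lemma
\ref{gauge}(ii). Therefore $\bar h=0$.

It follows that $h_j^\infty=0$. By Proposition \ref{rigid}, $h_j$ is a
multiple of $\Theta_j$. Since $\lambda=0$, we conclude that $h_j=0$.
\quad$\Box$

\section{The Einstein metrics}

\noindent{\bf Proof of Theorem \ref{main}:}
Write $\Phi(h)=2E+Lh+\mathcal{Q}(h)$. The remainder consists of terms of
the types $h*\nabla^2h$, $\nabla h*\nabla h$ and $\Rm*h*h$, with
coefficients depending smoothly on $h$, together with similar terms
supported where $\psi_j\neq0$. As $r^2w\leq C$, for small $\|h\|$ and
$\|h'\|$ we have
$$
\|\mathcal{Q}(h)-\mathcal{Q}(h')\|_*\leq C(\|h\|+\|h'\|)\|h-h'\| .
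$$
By \nn{sizes} and Proposition \ref{inverse}, for large $N$ the map
$h\mapsto-L^{-1}(2E+\mathcal{Q}(h))$ is a contraction of a ball
$\|h\|\leq C\ve^{2/3}$. Its fixed point solves $\Phi(h)=0$, and it is
smooth by elliptic regularity.

It remains to show that $g=g_\ve+h$ is Einstein. Write
$\lambda_j=\lambda_j(h)$. The field $\pa_t$ is Killing for $g$. Subtract
a multiple of it from $Y(h)$ to obtain a field $Y$ with $dt(Y)(q_1)=0$.
Applying $\beta_g$ to \nn{Phi} gives
\begin{equation}\label{Yeq}
\Delta_gY+\Ric_g(Y)=\sum_j\lambda_j\,\beta_gf_j .
\end{equation}
We claim that $Y$ and all the $\lambda_j$ vanish when $N$ is large.
Suppose not. The equation is linear in $(Y,\lambda_j)$, so along a
sequence we may normalise its solution by
$$
\sup|Y|+\ve^{-2}\sum|\lambda_j|=1 .
$$
The right side of \nn{Yeq} is then supported in the cores and has bounded
$*$-norm. The left side differs from $\Delta_{g_\ve}Y+3Y$ by at most
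$C\ve^{2/3}\|Y\|$ in this norm. So $\|Y\|\leq C$ by Lemma \ref{deriv}.
Pass to limits $\bar Y$, $Y_j$ and $\lambda_j'=\lim\ve^{-2}\lambda_j$.

The field $\bar Y$ is continuous and solves $\Delta\bar Y+3\bar Y=0$ off
the walls. By Lemma \ref{gauge}(i), $\bar Y=\omega_2(\sigma)\pa_t$. On
$Z_j$ we have $\Delta Y_j=\lambda_j'\beta f_j$, and by (L1) there is a
constant $b_j$ with $Y_j-b_j\xi=O(R^{-3/4})$. Then
$\Delta_0(Y_j-b_j\xi)=O(R^{-15/4})$, and so
$$
Y_j=b_j\xi+y_j/R+O(R^{-7/4})
$$
for a constant vector $y_j$. Apply Green's formula to $Y_j-b_j\xi$ and
each of the harmonic fields $\xi$ and $\grad\tilde s$. As $f_j$ is
trace-free,
$$
\int\langle\beta f_j,\xi\rangle=0,\qquad
\int\langle\beta f_j,\grad\tilde s\rangle=-\int\zeta_j|\Theta_j|^2\neq0 .
$$
So the $t$ component of $y_j$ is zero, and its $s$ component is
$\lambda_j'$ times a non-zero constant. By Lemma \ref{flux},
$[\pa_s\bar Y]=-2ky_j/A_j$. Since $\bar Y$ has no $s$ component,
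$\lambda_j'=0$. Also $\omega_2'$ is continuous. By \nn{vf} the function
$vG_{tt}\omega_2'$ is then constant, and it vanishes at the ends. As
$\omega_2(q_1)=0$, we obtain $\bar Y=0$. Each $Y_j$ is now harmonic and
tends to zero, so it vanishes. By (L2) this contradicts the
normalisation, and the claim is proved.

Equation \nn{Phi} therefore reduces to $\Ric(g)=3g$. By Lemma \ref{top}
this is a metric $g_N$ on $M$. Since $\sup|h|\to0$, its volume is
$(1+o(1))\,\ve^4\int v\,d\sigma$. \quad$\Box$

\medskip

\noindent{\bf Remarks:} The level sets of $\sigma$ have diameter at most
$C\ve$, so $(M,g_N)$ converges to the interval
$[\sigma_0,\sigma_{n+1}]$. For $\CP^2$ there is a single wall, at the
midpoint, and the curvature concentrates there in one Chen-Teo instanton.

Since the volumes tend to zero, for large $N$ the metrics are not
Hermitian, by \cite{LeBH}, and not toric, by the compactness theorem of
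\cite{LS}. The theorem covers the del Pezzo surfaces
$\CP^2\#2\overline{\CP}{}^2$ and $\CP^2\#3\overline{\CP}{}^2$, as well as
$\CP^2$.

The inequality $3|\tau|\leq\chi$ appears because a Chen-Teo instanton
contributes 3 to $\chi$ and 1 to $|\tau|$. In particular the construction
does not reach $\CP^2\#\CP^2$. The assumption $\tau\neq0$ is used only to
identify the manifold in Lemma \ref{top}.

Our analysis concerns circle-invariant deformations of the Einstein
equation. It does not determine the first cohomology of the detour
complex of \cite{BrGo} at $g_N$. So we do not know whether these
structures are isolated in the obstruction-flat moduli space.

\end{document}
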